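# On the rigidity of $C^{1,\alpha}$ isometric immersions in higher dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^{1,\alpha}$ isometric immersion of codimension $k$, with $\alpha>\frac{k+1}{k+2}$, solves a linear system whose coefficients are given by the curvature. This extends Borisov's rigidity theorem to hypersurfaces of every dimension, with the same exponent $\frac23$, and gives rigidity and non-immersion theorems in higher codimension.

## 1. Introduction

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n$. A $C^1$ map $u:M\to\mathbb R^{n+k}$ is an isometric immersion if $\langle\partial_iu,\partial_ju\rangle=g_{ij}$. For $C^2$ maps the Gauss equation is a strong restriction. For $C^1$ maps it disappears: by the theorem of Nash and Kuiper [Na, Ku], every small piece of $M$ has an abundance of isometric immersions already when $k=1$. This flexibility persists in $C^{1,\alpha}$ for small $\alpha$ [CDS, CHI], and it reaches every $\alpha<1$ when the codimension is large [Ka]. In the opposite direction, Borisov [Bo] proved the following result.

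**Theorem 1.1.** *Let $(M,g)$ be a two-dimensional sphere of positive curvature, and let $u:M\to\mathbb R^3$ be an isometric immersion of class $C^{1,\alpha}$, $\alpha>\frac23$. Then $u(M)$ bounds a convex body, which is unique up to a rigid motion.*

Conti, De Lellis and Székelyhidi [CDS] gave a short proof. It computes the degree of the Gauss map and then uses Pogorelov's theory of surfaces of bounded extrinsic curvature. Flat surfaces were treated in [DP, LPS]. Behr and Olbermann [BO] extended the degree formula to hypersurfaces of even dimension $n$ and obtained bounded extrinsic curvature, but they need $\alpha>\frac n{n+1}$. In arbitrary codimension, De Lellis and Inauen [DI] showed that the Levi-Civita connection is preserved when $\alpha>\frac12$.

Gromov [Gr] asked where flexibility ends on the Hölder scale. To our knowledge, two basic questions on the rigid side have remained open.

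1. Does rigidity hold above Borisov's exponent $\frac23$ when $n\ge3$, even for the round sphere?
2. When $k\ge2$, does curvature give any local obstruction, or any rigidity, for some $\alpha<1$?

We answer both questions affirmatively. For tangent vectors $X,Y$ define the curvature $2$-form
$$
\Omega_{XY}(Z,Z')=g(R(Z,Z')Y,X),
$$
so that $\Omega_{XY}(X,Y)$ is the sectional curvature if $X,Y$ are orthonormal. Powers of forms are exterior powers.

**Theorem 1.2.** *Let $k\geq 1$ and let $u=(u^1,\dots,u^{n+k}):M\to\mathbb R^{n+k}$ be an isometric immersion. Suppose that every point has a coordinate neighborhood $U$ in which*
$$
Du\in C^{0,\frac12}(U)\quad\text{and}\quad \int_K|Du(x+h)-Du(x)|^{k+2}\,dx=o(|h|^{k+1})\ \text{ as } h\to0,
\tag{1.1}
$$
*for all compact $K\subset U$. Then, for all smooth vector fields $X,Y$ and all $A$,*
$$
\Omega_{XY}^{\,k}\wedge\nabla^2u^A(X,\cdot)=0\qquad\text{and}\qquad \Omega_{XY}^{\,k+1}=0 .
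\tag{1.2}
$$
*Moreover, $u$ is $C^\infty$ in a neighborhood of every $k$-nondegenerate point.*

Here $\nabla^2u^A$ is the Riemannian Hessian in the sense of distributions. A point $x$ is *$k$-nondegenerate* if there is no covector $\xi\neq0$ at $x$ such that $\Omega_{XY}^{\,k}\wedge\xi=0$ for all $X,Y\in T_xM$. This condition involves only the metric.

We call a map satisfying (1.1) *admissible*. Every map of class
$$
C^{1,\alpha},\qquad \alpha>\frac{k+1}{k+2},
$$
is admissible, and so is every map in the little Hölder class of exponent $\frac{k+1}{k+2}$. If $k=1$, a $C^{1,\alpha}$ map with $\alpha>\frac12$ is also admissible when $D^2u$ is a measure, since the integral in (1.1) is then $O(|h|^{2\alpha+1})$.

Taking $k=1$ answers the first question. Unlike Theorem 1.1, the result is local.

**Corollary 1.3.** *Let $M$ be connected, $n\ge3$ and $\alpha>\frac23$. If $g$ has positive sectional curvature, then every $C^{1,\alpha}$, or merely admissible, isometric immersion $M\to\mathbb R^{n+1}$ is smooth, and any two differ by a rigid motion. If $g$ has negative sectional curvature, there is no such immersion.*

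In particular, a connected open piece of the round sphere $\mathbb S^n$, $n\ge3$, cannot be bent in $\mathbb R^{n+1}$ within this class.

The next two corollaries answer the second question. Let $h_1,\dots,h_k$ be the components of the second fundamental form of a smooth immersion in an orthonormal normal frame. The immersion has *type number at least three* at a point if there are tangent vectors $X_1,X_2,X_3$ such that the $3k$ covectors $h_a(X_i,\cdot)$ are linearly independent. An example is the standard embedding of a product of $k$ round spheres, each of dimension at least three.

**Corollary 1.4.** *Let $M$ be connected, and let $u_0:M\to\mathbb R^{n+k}$ be a smooth isometric immersion of type number at least three everywhere. Then every admissible isometric immersion $M\to\mathbb R^{n+k}$ differs from $u_0$ by a rigid motion.*

**Corollary 1.5.** *Let $n\ge2k+2$. For a residual set of smooth metrics on $M$, no nonempty open subset of $M$ has an admissible isometric immersion into $\mathbb R^{n+k}$. The same is true for the complex projective and complex hyperbolic spaces of real dimension $n$.*

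Thus an existence theorem covering all smooth $n$-dimensional metrics and all $\alpha<1$ requires codimension at least $\lfloor n/2\rfloor$, even locally.

The method comes from the proof of Gromov's non-embedding theorem for Heisenberg groups by Hajłasz and Schikorra [HS]; see also [HMS, Sc]. They observe that mollifying a $\gamma$-Hölder map violates the contact equation only by $\varepsilon^{2\gamma-1}$. An algebraic identity and one integration by parts reduce their problem to the product of this error with $k$ derivatives of the map. That product has size $\varepsilon^{2\gamma-1}\varepsilon^{k(\gamma-1)}$, which produces the exponent $\frac{k+1}{k+2}$.

In our setting the connection form $\langle Xu,d(Yu)\rangle$ replaces the contact form, and the Gauss equation supplies the algebraic identity. The new step is to remove the rough factors from the limiting identity one at a time, until what remains is linear in $u$.

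Several other ingredients are known:

- For smooth immersions, (1.2) is elementary exterior algebra. Identities of this type underlie Allendoerfer's theorem [Al], and the rank bound was used by Agaoka and Kaneda [AK].
- The quadratic estimate in Lemma 2.1 goes back to [CET, CDS].
- Lemma 2.2 is a version of the usual calculus of distributional Jacobians [BN, Zu, HMS].
- Iwaniec and Martin [IM] obtained regularity for weakly conformal maps by a similar passage from a nonlinear constraint to a linear elliptic system.

**Remark 1.6.** We do not claim that the exponents are optimal. In particular, we do not decide whether the critical exponent for hypersurfaces is $\frac12$, the value suggested in [Gr]. The identities (1.2) carry no information when $n\le2k$, or when $k\geq2$ and $g$ has constant curvature.

## 2. Preliminaries

Throughout this section $u$ is as in Theorem 1.2. We work in a small coordinate ball $B$ with $\overline B\subset U$, and all forms are smooth on $\overline B$. Constants implicit in $\lesssim$ do not depend on $\varepsilon$, and the symbols $o$ and $O$ refer to $\varepsilon\to0$. Put
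$$
p=k+2,\qquad \delta=\frac1p,\qquad \|T\|_{(m)}=\|T\|_{L^{p/m}(B)}\quad(0\le m\le p),
$$
where $\|T\|_{(0)}$ is the supremum norm. Hölder's inequality then reads
$$
\|T\wedge S\|_{(m+l)}\lesssim\|T\|_{(m)}\|S\|_{(l)}\qquad(m+l\le p).
$$
The second condition in (1.1) says that $\|Du(\cdot+h)-Du\|_{(1)}=o(|h|^{1-\delta})$, and the same holds on a slightly larger ball.

### 2.1. Mollification of an isometric immersion

Let $\phi_\varepsilon$ be a standard mollifier, and put
$$
u_\varepsilon=u*\phi_\varepsilon,\qquad \hat g_{ij}=\langle\partial_iu_\varepsilon,\partial_ju_\varepsilon\rangle .
$$
Since $Du_\varepsilon\to Du$ uniformly, $u_\varepsilon$ is a smooth immersion for small $\varepsilon$, and $\hat g\to g$ uniformly. A hat will always mark an object computed from the metric $\hat g$.

**Lemma 2.1.** *We have*
$$
\|Du_\varepsilon-Du\|_{(1)}=o(\varepsilon^{1-\delta}),\qquad \|D^2u_\varepsilon\|_{(1)}=o(\varepsilon^{-\delta}).
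\tag{2.1}
$$
*The derivatives $D\hat g$ are uniformly bounded, and*
$$
\|\hat g-g\|_{(2)}+\|D\hat g-Dg\|_{(2)}=o(\varepsilon^{1-2\delta}).
\tag{2.2}
$$

*Proof.* To get (2.1), integrate $Du(x-y)-Du(x)$ against $\phi_\varepsilon(y)$ and $D\phi_\varepsilon(y)$, and apply Minkowski's inequality.

Since $u$ is isometric,
$$
(g_{ij}*\phi_\varepsilon-\hat g_{ij})(x)=\frac12\iint\big\langle\partial_iu(y)-\partial_iu(z),\,\partial_ju(y)-\partial_ju(z)\big\rangle\,\phi_\varepsilon(x-y)\phi_\varepsilon(x-z)\,dy\,dz .
$$
A derivative in $x$ falls on the kernel, whose $L^1$ norm then becomes $O(\varepsilon^{-1})$. After differentiating, substitute $y=x-a$ and $z=x-b$, where $|a|,|b|\le\varepsilon$. As a function of $x$, the inner product is $O(\varepsilon)$ in the supremum norm, by the first condition in (1.1). It is $o(\varepsilon^{2-2\delta})$ in $\|\cdot\|_{(2)}$, by the second.

Hence $g*\phi_\varepsilon-\hat g$ and its first derivatives are uniformly bounded, and they are $o(\varepsilon^{1-2\delta})$ in $\|\cdot\|_{(2)}$. Finally, $g*\phi_\varepsilon-g=O(\varepsilon)$ in $C^1$, because $g$ is smooth. $\square$

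Consequently, a smooth function of $(\hat g,D\hat g)$, such as a Christoffel symbol, is uniformly bounded. It differs from its value at $(g,Dg)$ by $o(\varepsilon^{1-2\delta})$ in $\|\cdot\|_{(2)}$.

### 2.2. Products of differential forms

For a form $T$ and $0\le m\le p$, define
$$
\|T\|_m^+=\|T\|_{(m)}+\|dT\|_{(m)},\qquad
\|T\|_m^-=\sup\Big\{\Big|\int_BT\wedge\psi\Big|:\ \|\psi\|^+_{p-m}\le1\Big\},
$$
where $\psi$ ranges over smooth compactly supported forms of complementary degree. Integration by parts and Hölder's inequality give
$$
\|a+db\|_m^-\lesssim\|a\|_{(m)}+\|b\|_{(m)},
\tag{2.3}
$$
$$
\|T\wedge S\|^{\pm}_{m+l}\lesssim\|T\|_m^{\pm}\,\|S\|_l^+\qquad(m+l\le p).
\tag{2.4}
$$
For the minus sign in (2.4), use $S\wedge\psi$ as a test form for $T$.

We write $T_\varepsilon\rightharpoonup0$ for convergence to zero in the sense of distributions. It holds whenever $\|T_\varepsilon\|_m^-\to0$ for some $m$.

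For $1\le m\le k+1$, we say that a family of forms $T_\varepsilon$ has *order $m$* if
$$
\|T_\varepsilon\|_m^+=o(\varepsilon^{-m\delta})\qquad\text{and}\qquad\|T_\varepsilon-T_{\varepsilon/2}\|_m^-=o(\varepsilon^{1-m\delta}).
$$
The order is preserved by sums and by multiplication by a fixed smooth form.

**Lemma 2.2.**

(a) *If $c$ is smooth near the graph of $Du$ over $\overline B$, then $c_\varepsilon=c(x,Du_\varepsilon(x))$ and $dc_\varepsilon$ have order $1$.*

(b) *If $T_\varepsilon$ and $S_\varepsilon$ have orders $m$ and $l$, with $m+l\le k+1$, then $T_\varepsilon\wedge S_\varepsilon$ has order $m+l$.*

(c) *If $T_\varepsilon$ has order $m\le k+1$, $T_\varepsilon\rightharpoonup0$, and $S_\varepsilon$ has order $1$, then $T_\varepsilon\wedge S_\varepsilon\rightharpoonup0$.*

*Proof.* (a) The functions $c_\varepsilon$ are bounded, and
$$
|dc_\varepsilon|\lesssim1+|D^2u_\varepsilon|,\qquad |c_\varepsilon-c_{\varepsilon/2}|\lesssim|Du_\varepsilon-Du_{\varepsilon/2}| .
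$$
Now use (2.1) and (2.3).

(b) Apply (2.4) to $T_\varepsilon\wedge S_\varepsilon$ and to both terms on the right of
$$
T_\varepsilon\wedge S_\varepsilon-T_{\varepsilon/2}\wedge S_{\varepsilon/2}=(T_\varepsilon-T_{\varepsilon/2})\wedge S_\varepsilon+T_{\varepsilon/2}\wedge(S_\varepsilon-S_{\varepsilon/2}).
$$

(c) Since $T_\varepsilon\rightharpoonup0$, every test form $\psi$ satisfies
$$
\int_BT_\varepsilon\wedge\psi=\sum_{j\ge0}\int_B\big(T_{2^{-j}\varepsilon}-T_{2^{-j-1}\varepsilon}\big)\wedge\psi .
$$
As $1-m\delta>0$, summing a geometric series gives $\|T_\varepsilon\|_m^-=o(\varepsilon^{1-m\delta})$. By (2.4),
$$
\|T_\varepsilon\wedge S_\varepsilon\|^-_{m+1}=o(\varepsilon^{1-(m+1)\delta}).
$$
This tends to zero, because $(m+1)\delta\le1$. $\square$

### 2.3. The Gauss and Codazzi equations

Fix vector fields $X,Y$ with constant coefficients in the chart, and write $\Omega=\Omega_{XY}$ and $\hat\Omega=\hat\Omega_{XY}$. Suppressing the index $\varepsilon$, put
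$$
\eta^A=\nabla^2u^A_\varepsilon(X,\cdot)=d(Xu_\varepsilon^A)-du^A_\varepsilon(\nabla X),\qquad \zeta^A=\nabla^2u_\varepsilon^A(Y,\cdot).
$$
These $1$-forms use the connection of $g$, and they have order $1$ by Lemma 2.2(a).

Define $\hat\eta^A$ and $\hat\zeta^A$ in the same way with $\hat\nabla$ in place of $\nabla$. Then
$$
d(Xu_\varepsilon)=du_\varepsilon(\hat\nabla X)+\hat\eta
\tag{2.5}
$$
is the splitting of an $\mathbb R^{n+k}$-valued $1$-form into its parts tangent and normal to $u_\varepsilon$. The Gauss equation for the smooth immersion $u_\varepsilon$ is
$$
\hat\Omega=\sum_A\hat\eta^A\wedge\hat\zeta^A .
\tag{2.6}
$$

**Lemma 2.3.** *Each of the quantities*
$$
\|\Omega-\hat\Omega\|_2^-,\qquad \|\eta-\hat\eta\|_{(2)},\qquad \Big\|\Omega-\sum_A\eta^A\wedge\zeta^A\Big\|_2^-
$$
*is $o(\varepsilon^{1-2\delta})$.*

*Proof.* By the definition of curvature, $\Omega=d\lambda-\mu$, where
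$$
\lambda(Z)=g(X,\nabla_ZY),\qquad \mu(Z,Z')=g(\nabla_ZX,\nabla_{Z'}Y)-g(\nabla_{Z'}X,\nabla_ZY).
$$
Likewise $\hat\Omega=d\hat\lambda-\hat\mu$. The coefficients of $\lambda$ and $\mu$ are smooth functions of the metric and its first derivatives. So the first estimate follows from Lemma 2.1 and (2.3).

Next, $\eta-\hat\eta=du_\varepsilon(\hat\nabla X-\nabla X)$. By Lemma 2.1, this form is uniformly bounded and is $o(\varepsilon^{1-2\delta})$ in $\|\cdot\|_{(2)}$. The same holds for $\zeta-\hat\zeta$.

Both differences are tangent to $u_\varepsilon$, while $\hat\eta$ and $\hat\zeta$ are normal. Therefore (2.6) gives
$$
\sum_A\eta^A\wedge\zeta^A=\hat\Omega+\sum_A(\eta^A-\hat\eta^A)\wedge(\zeta^A-\hat\zeta^A),
$$
and the last estimate follows. $\square$

After shrinking $B$, we can choose an orthonormal normal frame $\nu_1,\dots,\nu_k$ for $u_\varepsilon$ that is a fixed smooth function of $Du_\varepsilon$. Put
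$$
\omega_a=\langle d(Xu_\varepsilon),\nu_a\rangle,\qquad W=\omega_1\wedge\dots\wedge\omega_k .
$$
For an increasing multi-index $I=(A_1,\dots,A_m)$, write $\eta^I=\eta^{A_1}\wedge\dots\wedge\eta^{A_m}$, and similarly for $\hat\eta^I$. When $|I|=k$, let $c_I=\det(\nu_a^{A_b})_{a,b}$. These functions have order $1$.

The last assertion of the next lemma is the important one. It says that $dW$ is no larger than $W$, although it contains one more derivative.

**Lemma 2.4.** *The family $W$ has order $k+1$, and $\hat\eta^I=c_IW$ for $|I|=k$. Moreover,*
$$
\hat\Omega\wedge W=0\qquad\text{and}\qquad \|W\|_k^+=o(\varepsilon^{-k\delta}).
$$

*Proof.* Expanding the product gives
$$
W=\sum_{|I|=k}c_I\,d(Xu_\varepsilon^{A_1})\wedge\dots\wedge d(Xu_\varepsilon^{A_k}).
$$
This has order $k+1$ by Lemma 2.2. Since $\hat\eta^A=\sum_a\nu_a^A\omega_a$, we get $\hat\eta^I=c_IW$ and $\hat\eta^A\wedge W=0$. By (2.6), $\hat\Omega\wedge W=0$.

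Let $\tau=du_\varepsilon(\hat\nabla X)$. This form is uniformly bounded by Lemma 2.1. From (2.5) and $\langle d\nu_a,\nu_a\rangle=0$ we obtain the Codazzi equation
$$
d\omega_a=\sum_Ad\nu_a^A\wedge d(Xu_\varepsilon^A)=\sum_Ad\nu_a^A\wedge\tau^A+\sum_{b\ne a}\langle d\nu_a,\nu_b\rangle\wedge\omega_b .
$$
In $dW$, the form $d\omega_a$ is multiplied by every $\omega_b$ with $b\ne a$, so the last sum contributes nothing. Since $|\omega_a|+|d\nu_a|\lesssim|D^2u_\varepsilon|$, we conclude that
$$
|W|+|dW|\lesssim|D^2u_\varepsilon|^k .
$$
The estimate now follows from (2.1). $\square$

### 2.4. Ellipticity

**Lemma 2.5.** *Let $x_o$ be $k$-nondegenerate. Suppose that a distribution $w$, defined in a chart around $x_o$, satisfies $\Omega_{XY}^{\,k}\wedge\nabla^2w(X,\cdot)=0$ for all constant vector fields $X,Y$. Then $w$ is smooth near $x_o$.*

*Proof.* The operator $w\mapsto\Omega_{XY}^{\,k}\wedge\nabla^2w(X,\cdot)$ has principal symbol $\xi(X)\,\Omega_{XY}^{\,k}\wedge\xi$.

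Fix $\xi\ne0$ at $x_o$. The pairs $(X,Y)$ with $\Omega_{XY}^{\,k}\wedge\xi\ne0$ form a nonempty open set. Hence one of them also satisfies $\xi(X)\ne0$, and for this pair the symbol does not vanish at $\xi$.

By compactness of the unit sphere, finitely many pairs suffice for all $\xi$. Let $P_1,\dots,P_s$ be the scalar components of the corresponding operators. They have smooth real coefficients, and their second-order symbols have no common real zero $\xi\neq0$ at $x_o$. Thus $\sum_lP_l^*P_l$ is elliptic of order four near $x_o$. It annihilates $w$, so $w$ is smooth there by elliptic regularity. $\square$

## 3. Proof of Theorem 1.2

The statement is local, so we use the setting of Section 2. The left-hand sides of (1.2) are polynomials in the components of $X$ and $Y$, with distributional coefficients. It therefore suffices to consider constant $X$ and $Y$.

We prove by induction on $j=1,\dots,k+1$ that
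$$
\Omega^j\wedge\eta^I\rightharpoonup0\qquad\text{for every } I \text{ with } |I|=k+1-j .
\tag{3.1}
$$

*The case $j=1$.* By Lemma 2.4, $\Omega\wedge W=(\Omega-\hat\Omega)\wedge W$. Hence (2.4) and Lemmata 2.3 and 2.4 give
$$
\|\Omega\wedge W\|_p^-\lesssim\|\Omega-\hat\Omega\|_2^-\,\|W\|_k^+=o\big(\varepsilon^{1-2\delta}\,\varepsilon^{-k\delta}\big)=o(1).
$$
This is the counterpart of the final estimate in [HS].

The family $\Omega\wedge W$ has order $k+1$, and $c_I$ has order $1$. By Lemma 2.2(c),
$$
\Omega\wedge\hat\eta^I=c_I\,\Omega\wedge W\rightharpoonup0\qquad(|I|=k).
$$
We may replace $\hat\eta^I$ by $\eta^I$, because Lemma 2.3 and (2.1) give
$$
\|\eta^I-\hat\eta^I\|_{(k+1)}\lesssim\|\eta-\hat\eta\|_{(2)}\big(\|\eta\|_{(1)}+\|\hat\eta\|_{(1)}\big)^{k-1}=o(\varepsilon^{1-(k+1)\delta})\to0 .
$$
This proves (3.1) for $j=1$.

*The inductive step.* Assume (3.1) for some $j\le k$, and let $|I|=k-j$. Put $E=\Omega-\sum_A\eta^A\wedge\zeta^A$. Since $2$-forms commute with all forms,
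$$
\Omega^{j+1}\wedge\eta^I=E\wedge\Omega^j\wedge\eta^I+\sum_A\big(\Omega^j\wedge\eta^I\wedge\eta^A\big)\wedge\zeta^A .
$$
By (2.4) and Lemma 2.3, the first term satisfies
$$
\|E\wedge\Omega^j\wedge\eta^I\|^-_{k-j+2}=o(\varepsilon^{1-(k-j+2)\delta})\to0 .
$$
In the sum, each family in parentheses has order $k+1-j$, and it tends to zero in distributions by the inductive hypothesis. Its product with $\zeta^A$ tends to zero by Lemma 2.2(c). This proves (3.1) for $j+1$.

*Conclusion.* For $j=k$, (3.1) says that
$$
\Omega^k\wedge\nabla^2u^A_\varepsilon(X,\cdot)\rightharpoonup0 .
$$
The left side is a fixed linear differential operator with smooth coefficients, applied to $u_\varepsilon^A$. Letting $\varepsilon\to0$ gives the first identity in (1.2).

For $j=k+1$, the left side of (3.1) is $\Omega^{k+1}$, which does not depend on $\varepsilon$. This gives the second identity.

Smoothness near $k$-nondegenerate points follows by applying Lemma 2.5 to each $u^A$. $\square$

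## 4. Proofs of the corollaries

We use Allendoerfer's theorem [Al], see [DT, Chapter 4], which for $k=1$ is the Beez–Killing theorem:

*If $M$ is connected and a smooth isometric immersion $u_0:M\to\mathbb R^{n+k}$ has type number at least three everywhere, then every smooth isometric immersion $M\to\mathbb R^{n+k}$ differs from $u_0$ by a rigid motion.*

Rigid motions are allowed to reverse orientation.

*Proof of Corollary 1.3.* Suppose that $\xi\neq0$ and $\Omega_{XY}\wedge\xi=0$ for all $X,Y$. Then every $\Omega_{XY}$ vanishes on $\ker\xi$. Since $n\ge3$, this kernel contains a plane, and that plane has zero sectional curvature. Under either curvature assumption, every point is therefore $1$-nondegenerate, and an admissible isometric immersion is smooth by Theorem 1.2.

The products $\kappa_i\kappa_j$, $i\neq j$, of its principal curvatures are sectional curvatures. They cannot all be negative, because two of any three nonzero numbers have the same sign. If they are all positive, the second fundamental form has rank $n\ge3$, and the Beez–Killing theorem applies. $\square$

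*Proof of Corollary 1.4.* At a given point choose $X_1,X_2,X_3$ as in the definition of the type number. Let $V_i$ be the span of the $k$ covectors $h_a(X_i,\cdot)$. The Gauss equation for $u_0$ gives, for $i\ne j$,
$$
\Omega_{X_iX_j}^{\,k}=k!\,\bigwedge_{a=1}^k\big(h_a(X_i,\cdot)\wedge h_a(X_j,\cdot)\big).
$$
Hence $\Omega_{X_iX_j}^{\,k}\wedge\xi=0$ exactly when $\xi\in V_i\oplus V_j$. Since the sum $V_1\oplus V_2\oplus V_3$ is direct, the three spaces $V_i\oplus V_j$ have trivial intersection. Thus every point is $k$-nondegenerate.

By Theorem 1.2, every admissible isometric immersion into $\mathbb R^{n+k}$ is smooth, and Allendoerfer's theorem applies. $\square$

*Proof of Corollary 1.5.* By (1.2), it suffices to find a dense set of points at which some $\Omega_{XY}^{\,k+1}$ is nonzero.

Consider a complex space form of holomorphic sectional curvature $c\ne0$, with Kähler form $\sigma=g(J\cdot,\cdot)$. For a unit vector $X$,
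$$
\Omega_{X,JX}=\frac c2\big(\sigma+X^\flat\wedge(JX)^\flat\big).
$$
This form has rank $n\geq 2k+2$, so its $(k+1)$-st power is nonzero. This proves the second assertion.

For the first assertion, fix $x\in M$. Let $\mathcal G_x$ be the set of metrics for which some $\Omega_{XY}^{\,k+1}$ is nonzero at $x$. It is open in the $C^\infty$ topology.

To see that it is dense, let $R'$ be the curvature tensor of $\mathbb{CP}^{k+1}\times\mathbb R^{n-2k-2}$, transferred to $T_xM$ by a linear isomorphism. Choose $X,Y$ with $(\Omega'_{XY})^{k+1}\ne0$. Given a metric $g$, work in its normal coordinates at $x$ and add $t$ times a suitable cut-off symmetric tensor with quadratic coefficients. This changes the curvature tensor at $x$ from $R$ to $R+tR'$. The polynomial
$$
t\mapsto(\Omega_{XY}+t\,\Omega'_{XY})^{k+1}
$$
is not identically zero, so the perturbed metric lies in $\mathcal G_x$ for all small $t\ne0$.

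The intersection of the sets $\mathcal G_x$, over a countable dense set of points $x$, is the required residual set. $\square$

## References

[AK] Y. Agaoka, E. Kaneda, *On local isometric immersions of Riemannian symmetric spaces*, Tôhoku Math. J. 36 (1984).

[Al] C. B. Allendoerfer, *Rigidity for spaces of class greater than one*, Amer. J. Math. 61 (1939).

[BO] S. Behr, H. Olbermann, *Extrinsic curvature of codimension one isometric immersions with Hölder continuous derivatives*, preprint (2016).

[Bo] Yu. F. Borisov, *The parallel translation on a smooth surface I–IV*, Vestnik Leningrad. Univ. (1958–1959).

[BN] H. Brezis, H.-M. Nguyen, *The Jacobian determinant revisited*, Invent. Math. 185 (2011).

[CHI] W. Cao, J. Hirsch, D. Inauen, *A Nash–Kuiper theorem for isometric immersions beyond Borisov's exponent*, preprint (2025).

[CET] P. Constantin, W. E, E. S. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).

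[CDS] S. Conti, C. De Lellis, L. Székelyhidi Jr., *$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings*, Abel Symp. 7, Springer, 2012.

[DT] M. Dajczer, R. Tojeiro, *Submanifold Theory: Beyond an Introduction*, Springer, 2019.

[DI] C. De Lellis, D. Inauen, *$C^{1,\alpha}$ isometric embeddings of polar caps*, Adv. Math. 363 (2020).

[DP] C. De Lellis, M. R. Pakzad, *The geometry of $C^{1,\alpha}$ flat isometric immersions*, Proc. Roy. Soc. Edinburgh Sect. A.

[Gr] M. Gromov, *Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems*, Bull. Amer. Math. Soc. 54 (2017).

[HMS] P. Hajłasz, J. Mirra, A. Schikorra, *Hölder continuous mappings, differential forms and the Heisenberg groups*, arXiv:2503.11506.

[HS] P. Hajłasz, A. Schikorra, *On the Gromov non-embedding theorem*, arXiv preprint (2023).

[IM] T. Iwaniec, G. Martin, *Quasiregular mappings in even dimensions*, Acta Math. 170 (1993).

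[Ka] A. Källén, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16 (1978).

[Ku] N. H. Kuiper, *On $C^1$-isometric imbeddings I, II*, Indag. Math. 17 (1955).

[LPS] S. Li, M. R. Pakzad, A. Schikorra, *Fractional Sobolev isometric immersions of planar domains*, Ann. Sc. Norm. Super. Pisa Cl. Sci.

[Na] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).

[Sc] A. Schikorra, *Hölder maps under Pfaffian constraints*, arXiv:2607.03667.

[Zu] R. Züst, *Integration of Hölder forms and currents in snowflake spaces*, Calc. Var. Partial Differential Equations 40 (2011).
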